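\documentclass[10pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{mythm}[subsection]{Theorem}
\newtheorem{mylem}[subsection]{Lemma}
\newtheorem{myprop}[subsection]{Proposition}
\newtheorem{mycor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{mydefn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{myrem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\bb}{\mathbb}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\wt}{\widetilde}
\newcommand{\iso}{\stackrel{\sim}{\longrightarrow}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}

\title[Faltings Extension and Sen Foliation]{Faltings Extension and Sen Foliation for Arbitrary \'Etale Towers over $p$-adic Varieties}
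\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth variety over a complete algebraically closed extension of $\bb{Q}_p$. We show that one finite-dimensional space of rational vector fields describes, up to bounded error, the wild ramification of all finite \'etale Galois covers of $X$ at all divisorial points. We deduce that every Galois tower over $X$, with arbitrary profinite Galois group, has a canonical algebraic foliation which plays the role of the kernel of the geometric Sen operator. It determines how the Faltings extension splits at each divisorial point of the tower. In particular, if one divisorial residue field is perfectoid, then all of them are. For projective surfaces, this forces the completed cohomology to vanish above the middle degree.

\noindent\emph{2020 Mathematics Subject Classification.} Primary 14G45; Secondary 14F30, 14G22, 11S15.
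\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
For a $p$-adic field with imperfect residue field, differential forms define Galois cohomology classes. This was made precise by Hyodo \cite{hyodo}, following Tate \cite{tate} and Fontaine \cite{fontaine}. He \cite{he21} realized these classes by the connecting map of a canonical \emph{Faltings extension}, and used it to construct the Hodge-Tate filtration of an abelian variety. The connecting map is an isomorphism over the field itself, while it vanishes over a perfectoid extension. For a general infinite extension, one would like to know which forms are killed.

Suppose that the extension comes from a Galois tower of \'etale covers of a variety. If the Galois group is a \emph{$p$-adic Lie group}, the question is governed by Sen theory. Sen \cite{sen} compared ramification with the Lie filtration for local fields. Pan \cite{pan}, Rodr\'iguez Camargo \cite{rc} and He \cite{he24} developed geometric Sen operators, which map tangent vectors to the Lie algebra. He proved that their injectivity makes the residue fields of the tower perfectoid, and deduced the Calegari-Emerton vanishing conjecture for Shimura varieties \cite{he24}.

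Many natural towers have no Lie algebra: think of the universal cover, the maximal pro-$p$ cover, or the tower of an $\bb{F}_p[[T]]$-local system. The Galois cohomology of each individual valuation field is computed in \cite{he25}, but this does not relate different points of the tower to each other. In this paper we show that, for an arbitrary tower, the answers at all divisorial points come from a single algebraic foliation.

\subsection{}
Let $C$ be a complete algebraically closed non-archimedean extension of $\bb{Q}_p$, with residue field $k$. Let $X$ be a smooth connected variety over $C$ of dimension $d\geq 1$, not necessarily proper, with function field $M$. We put $T=\Der_C(M)$ and $\Omega=\Omega^1_{M/C}$. A \emph{cover} of $X$ means a connected finite \'etale Galois cover.

A \emph{divisorial point} $x$ of $X$ is an absolute value on $M$ extending that of $C$, whose residue field has transcendence degree $d$ over $k$. The completion $\cH(x)$ of $M$ has imperfect residue field; we write $\cO_x$ for its valuation ring. If $y$ is a divisorial point of a cover $Y$, an element $v\in\cH(y)\otimes_MT$ is a bounded derivation of $\cH(y)$. Its operator norm $\|v\|_y$ measures the wild ramification of $Y$ in the direction $v$.

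Our first main result is uniform over all covers (cf. \ref{ssec:frames}).

\begin{mythm}\label{thm:frame}
There are a finite-dimensional $C$-subspace $P\subseteq T$ and, for each divisorial point $x$ of $X$, a constant $c_x\geq1$, with the following property. For every cover $Y$ of $X$ there is an $M$-basis $v_1,\dots,v_d\in P$ of $T$ such that
\begin{align}\label{eq:frame}
c_x^{-1}\max_j|f_j|_y\ \leq\ \|f_1v_1+\dots+f_dv_d\|_y\ \leq\ c_x\max_j|f_j|_y
\end{align}
for every divisorial point $x$, every $y$ above $x$, and all $f_1,\dots,f_d\in\cH(y)$.
\end{mythm}

\begin{mycor}\label{cor:diff}
Write $\Omega^1_{\cO_y/\cO_x}\cong\bigoplus_{j=1}^d\cO_y/a_j(Y,x)\cO_y$ with $|a_1(Y,x)|\geq\dots\geq|a_d(Y,x)|$. For any divisorial points $x,x'$ of $X$, the ratios $|a_j(Y,x)|/|a_j(Y,x')|$ are bounded independently of the cover $Y$.
\end{mycor}

\subsection{}
A \emph{tower} $\wt X=(Y_n)_{n\geq0}$ is an inverse system of covers of $X$. Every quotient of $\pi_1^{\textrm{\'et}}(X)$ defines one. A divisorial point $\wt x=(y_n)_n$ of $\wt X$ is a compatible system of points above a divisorial point $x$. Let $\cH(\wt x)$ be the completion of $\bigcup_n\cH(y_n)$, $G_{\wt x}$ its absolute Galois group, and $C_x$ its completed algebraic closure. The connecting map of the Faltings extension is the linear map
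\begin{align}
\delta:\cH(\wt x)\otimes_M\Omega\longrightarrow H^1(G_{\wt x},C_x(1))
\end{align}
sending $\df\log f$ to the Kummer class of $f$ (cf. \ref{thm:hyodo}). Our second main result is the following (cf. section \ref{sec:fol}).

\begin{mythm}\label{thm:main}
For any tower $\wt X$, there is a unique $M$-subspace $\cF\subseteq T$, stable under the Lie bracket and spanned by elements of $P$, which has the following properties for every divisorial point $\wt x=(y_n)_n$.
\begin{enumerate}[\rm (i)]
\item A vector field $v\in T$ lies in $\cF$ if and only if $\sup_n\|v\|_{y_n}<\infty$.
\item The kernel of $\delta$ consists of the forms vanishing on $\cF$. For every $q\geq0$, the cup product induces an isomorphism
\begin{align}
\cH(\wt x)\otimes_M\wedge^q\cF^\vee\iso H^q(G_{\wt x},C_x(q)).
\end{align}
\item The field $\cH(\wt x)$ is perfectoid if and only if $\cF=0$.
\item Let $z\in X(C)$ be a point where the foliation $\cF$ is a subbundle of the tangent bundle. Then the leaf through $z$ contains a polydisc around $z$, of dimension $\dim_M\cF$, over which all the $Y_n$ split.
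\end{enumerate}
\end{mythm}

Thus, a condition at one valuation controls all the divisorial points. It also has a consequence for global cohomology (cf. section \ref{sec:van}).

\begin{mycor}\label{cor:van}
Assume that $X$ is projective and that $\cF$ has codimension at least $2$ in $T$. Then
\begin{align}
\varinjlim\nolimits_nH^i_{\textrm{\rm\'et}}(Y_n,\bb{F}_p)=0\quad\text{for } i\geq2d-1.
\end{align}
In particular, if $X$ is a projective surface and $\cH(\wt x)$ is perfectoid for one divisorial point $\wt x$, then this colimit vanishes for $i>2$.
\end{mycor}

\begin{myrem}
For a single point $\wt x$, the link between differentials, Galois cohomology and perfectoidness is due to He \cite{he24,he25}. What is new in \ref{thm:main} is that the kernel of $\delta$ is defined over the function field and is independent of the point. We do not claim that $\wt X$ is a perfectoid space when $\cF=0$; this fails after blowing up a point of a surface.

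The proof of \ref{thm:frame} uses no almost purity. It combines Dwork's use of generic Taylor expansions (cf. \cite{kedlaya}), an inequality of Bernstein-Walsh type, and a Hermite-Pad\'e construction of the kind familiar from the theory of $G$-functions (cf. \cite{andre}). For curves, the relation between ramification and radii of convergence is studied in \cite{bp}, and the variation of the different in \cite{ctt}. The algebraicity of $X$ is essential (cf. \ref{rem:ex}).
\end{myrem}

\section{Notation}

\subsection{}\label{ssec:div}
We put $\theta=|p|^{1/(p-1)}$, so that $|n!|\geq\theta^n$. Divisorial points make sense for any finitely generated extension of $C$. We write $k(y)$ for the residue field of such a point $y$; its value group is $|C^\times|$.

Let $N/N_0$ be a finite extension of such fields and $x$ a divisorial point of $N_0$. For $g\in N$ with characteristic polynomial $S^m+b_1S^{m-1}+\dots+b_m$ over $N_0$, we put
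\begin{align}\label{eq:spec}
|g|_x=\max_{y|x}|g|_y=\max_j|b_j|_x^{1/j}.
\end{align}
We freely use that all norms on a finite-dimensional space over a complete field are equivalent, and that they admit almost orthogonal bases.

\subsection{}\label{ssec:coord}
Let $y$ be a divisorial point of a field $N$ of transcendence degree $d$. \emph{Coordinates} at $y$ are elements $t_1,\dots,t_d\in N\cap\cO_y$ whose reductions form a separating transcendence basis of $k(y)/k$. The restriction of $y$ to $C(t)$ is the Gauss norm. By the stability theorem (\cite{bgr} 5.3.2), finite extensions of the completion of $C(t)$ are defectless. So $\cH(y)$ is unramified over this completion. It follows that $\partial_j=\partial/\partial t_j$ and its divided powers $\partial_j^n/n!$ preserve $\cO_y$, and that the $p$-adic completion of $\Omega^1_{\cO_y/\cO_C}$ is the lattice
\begin{align}
\Omega_y=\bigoplus\nolimits_j\cO_y\,\df t_j\ \subseteq\ \cH(y)\otimes_N\Omega^1_{N/C},\qquad\text{with}\quad k(y)\otimes\Omega_y=\Omega^1_{k(y)/k}.
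\end{align}
We denote by $|\ |_y$ the norm on $q$-forms with unit ball $\wedge^q\Omega_y$ (the K\"ahler norm of \cite{temkin}). The dual norm on vector fields is the operator norm $\|v\|_y=\max_j|v(t_j)|_y$.

For a point $y'$ above $y$ in a finite extension, we have $\cO_{y'}\Omega_y\subseteq\Omega_{y'}$. So norms of forms decrease and norms of vector fields increase. Equality of the lattices holds if and only if $k(y')/k(y)$ is separable, i.e. $\cH(y')/\cH(y)$ is unramified.

\subsection{}
Let $Y$ be a cover of $X$ and $x$ a divisorial point of $M$, or of a subfield over which $M$ is finite. For $v\in T$, we put $\|v\|_{Y,x}=\max_{y|x}\|v\|_y$. If $x$ is a point of $M$, all the terms are equal, since $Y/X$ is Galois. We allow $Y=X$.

\section{Review of the Galois Cohomology of a Divisorial Point}

The following is the geometric form of the computation of Tate and Hyodo. We write $G_y$ for the absolute Galois group of $\cH(y)$, and $C_y$ for its completed algebraic closure.

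\begin{mythm}[cf. \cite{sch13} 5.5, \cite{schsur} 3.24]\label{thm:hyodo}
Let $y$ be a divisorial point of $N$.
\begin{enumerate}[\rm (i)]
\item There are $\cH(y)$-linear isomorphisms $\delta:\cH(y)\otimes_N\Omega^q_{N/C}\iso H^q(G_y,C_y(q))$, compatible with products, such that $\delta(\df\log f)$ is the Kummer class of $f$ for every $f\in N^\times$.
\item The torsion of $H^q(G_y,\cO_{C_y}(q))$ is killed by $p^2$. Its torsion-free quotient corresponds under $\delta$ to a module lying between $\wedge^q\Omega_y$ and $p^{-2}\wedge^q\Omega_y$.
\end{enumerate}
\end{mythm}
\begin{proof}
Take coordinates $t$ at $y$. The completion of $\cH(y)(t^{1/p^\infty})$ is perfectoid. Its valuation ring is the completed direct sum of the $\cO_yt^\alpha$ for $\alpha\in(\bb{Z}[1/p]\cap[0,1))^d$. By almost purity, its $\bb{Z}_p(1)^d$-cohomology is almost isomorphic to $H^*(G_y,\cO_{C_y})$. The summand $\alpha=0$ contributes the exterior algebra on the Kummer classes of the $t_j$, and the cohomology of the rest is killed by $\zeta_p-1$. This gives everything except the formula for an arbitrary $f$. That formula is (\cite{schsur} 3.24), applied to a smooth affinoid containing $y$ on which $f$ and the $t_j$ are invertible.
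\end{proof}

By the formula in (i), $\delta$ is independent of the coordinates and commutes with restriction to finite extensions.

\section{Comparison of Two Divisorial Points}

\begin{mylem}\label{lem:taylor}
Let $N/N_0$ be finite, $y$ a divisorial point of $N$ above $x$, and $B\subseteq N$ a subset spanning $N$ over $N_0$. For any $v\in\Der_C(N_0)$,
\begin{align}
\theta\|v\|_y\leq\max\Big(\|v\|_x,\ \sup_{f\in B}\limsup_{n}|v^nf|_y^{1/n}\Big).
\end{align}
\end{mylem}
\begin{proof}
Let $\lambda$ be larger than the right side. Choose a basis of $\cH(y)$ over $\cH(x)$ in $B$. By the Leibniz rule, the operator norm of $v^n$ on $\cH(y)$ is $o(\lambda^n)$. Hence $f\mapsto\sum_nv^n(f)s^n/n!$ is a bounded ring homomorphism from $\cH(y)$ to the power series converging on the closed disc of radius $\theta/\lambda$. Both norms are multiplicative. Applying the bound to the powers of $f$, we see that the homomorphism has norm at most $1$. The coefficient of $s$ gives $\theta|vf|_y\leq\lambda|f|_y$.
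\end{proof}

\subsection{}\label{ssec:chart}
We fix a divisorial point $x_0$ of $X$ and coordinates $t$ at $x_0$. Let $M_0=C(t)$ and let $\gamma$ be its Gauss point. We choose $h\in\cO_C[t]$ with $|h|_\gamma=1$ such that the integral closure $A$ of $C[t,1/h]$ in $M$ is \'etale over $C[t,1/h]$, and $\Spec A$ is open in $X$. After replacing $h$ by a multiple, any finitely many given elements of $T$ become derivations of $A$.

For a cover $Y$, let $B$ be the integral closure of $A$ in $C(Y)$. It is \'etale over $A$, so it is stable under derivations of $A$. Consider the normalized discrete valuations of $M_0$ attached to the prime factors of $h$ and to the hyperplane at infinity of $\bb{P}^d$, and all their extensions $w$ to $C(Y)$. For integers $m,m'\geq 0$, we say that $g\in B$ has \emph{poles of order $\leq(m,m')$} if $w(g)\geq-m$ above the factors of $h$ and $w(g)\geq-m'$ above infinity.

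For $z\in\cO_C^d$ and $r\in|C^\times|$ with $r<1$, we denote by $\gamma(z,r)$ the divisorial point of $M_0$ given by the supremum norm on the polydisc of center $z$ and radius $r$.

\begin{mylem}\label{lem:poles}
\mbox{ }
\begin{enumerate}[\rm (i)]
\item Let $v$ be a derivation of $A$ such that the $v(t_j)$ have poles of order $\leq(m,m')$. For $f\in B$, there is an integer $m_f$ such that $v^nf$ has poles of order $\leq(n(m+1)+m_f,\ n(m'+1)+m_f)$ for all $n$.
\item If $g\in B$ has poles of order $\leq(m,m')$ and $|h(z)|=1$, then
\begin{align}
|g|_{\gamma(z,r)}\leq|g|_\gamma\leq r^{-(m'+m\deg h)}|g|_{\gamma(z,r)}.
\end{align}
\end{enumerate}
\end{mylem}
\begin{proof}
(i) Let $\pi$ be a uniformizer of $w$ in $M_0$. The derivation $\pi\partial_j$ preserves the valuation ring of $w$ in $M_0$ and its maximal ideal. As the residue characteristic of $w$ is zero, the completion of $C(Y)$ is obtained from that of $M_0$ by an unramified extension followed by a root of a uniformizer. So $\pi\partial_j$ does not decrease $w$ on $C(Y)$, that is, $w(\partial_jg)\geq w(g)-1$. Now write $v=\sum_jv(t_j)\partial_j$.

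(ii) Let $b_j$ be the coefficients of the characteristic polynomial of $g$ over $M_0$. Then $h^{jm}b_j$ is a polynomial of degree at most $j(m'+m\deg h)$. Any polynomial $Q$ satisfies $|Q|_{\gamma(z,r)}\leq|Q|_\gamma\leq r^{-\deg Q}|Q|_{\gamma(z,r)}$, and $|h|_{\gamma(z,r)}=1$. We conclude by \eqref{eq:spec}.
\end{proof}

\begin{mylem}\label{lem:BW}
For divisorial points $x,x'$ of $X$, there is $c\geq1$ such that $|g|_{x'}\leq c^m|g|_x$ for every cover $Y$ and every $g\in B$ with poles of order $\leq(m,m)$.
\end{mylem}
\begin{proof}
By \eqref{eq:spec}, applied to $C(Y)/M$, we may assume $g\in A$. Let $\overline X$ be the normalization of $\bb{P}^d$ in $M$. Let $\Delta$ be the pullback of the sum of the divisor $h=0$ and the hyperplane at infinity. Then $g\in H^0(\overline X,\cO(m\Delta))$.

There is a strictly affinoid domain $U\subseteq(\Spec A)^{\an}$ with Shilov boundary $\{x\}$. Indeed, take $(t',h',A')$ as in \ref{ssec:chart} for $x$, with $\Spec A'\subseteq\Spec A$. The inverse image of $\{|t'_j|\leq1,\ |h'|=1\}$ is an affinoid having $x$ in its Shilov boundary, and we localize its reduction away from the other components (\cite{berk} 2.4.4). We have $|g|\leq|g|_x$ on $U$.

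Let $C'$ be a completed algebraic closure of $\cH(x')$, $z'\in X(C')$ the tautological point, and $z\in U(C)$. Any two points of an irreducible variety lie on an irreducible curve. So there are a smooth projective connected curve $Z$ over $C'$, a map $Z\to\overline X_{C'}$, and points $\zeta,\zeta'$ of $Z$ above $z,z'$. By Riemann-Roch, there is a nonconstant function $\varphi$ on $Z$, regular outside $\zeta$, vanishing on the divisor $\Delta|_Z$, with $\varphi(\zeta')\neq0$. Choose $R\in|C'^\times|$ so large that $|\varphi(\zeta')|\leq R$ and that $\{|\varphi|\geq R\}$ maps into $U$.

The function $g\varphi^m$ is regular outside $\zeta$. The Shilov boundary of the affinoid $\{|\varphi|\leq R\}$ lies in $\{|\varphi|=R\}$. Hence $|g|_{x'}|\varphi(\zeta')|^m\leq R^m|g|_x$, and we take $c=R/|\varphi(\zeta')|$.
\end{proof}

\begin{myprop}\label{prop:harnack}
Let $P\subseteq T$ be a finite-dimensional $C$-subspace, and $x,x'$ divisorial points of $X$. There is a constant $c$ such that $\|v\|_{Y,x'}\leq c\|v\|_{Y,x}$ for every cover $Y$ and every $v\in P$.
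\end{myprop}
\begin{proof}
We may assume that $P$ consists of derivations of $A$. By \ref{lem:poles} (i) and \ref{lem:BW}, there is $c'$, independent of $Y$ and $v$, such that for $f\in B$,
\begin{align}
\limsup_n|v^nf|_{x'}^{1/n}\leq c'\limsup_n|v^nf|_x^{1/n}\leq c'\|v\|_{Y,x}.
\end{align}
Since $P$ is finite-dimensional, we also have $\|v\|_{X,x'}\leq c''\|v\|_{X,x}\leq c''\|v\|_{Y,x}$. Now apply \ref{lem:taylor}.
\end{proof}

\section{Bases of Bounded Degree}

\subsection{}
We keep the notation of \ref{ssec:chart}, and regard $T$ as a vector space over $M_0$, of dimension $e=d\,[M:M_0]$. We fix a basis $\varepsilon_1,\dots,\varepsilon_e$ consisting of derivations of $A$, and put
\begin{align}
P_a=\Big\{\sum\nolimits_iQ_i\varepsilon_i\ \Big|\ Q_i\in C[t],\ \deg Q_i\leq a\Big\}.
\end{align}
Choose an integer $m_0$ such that all the $\varepsilon_i(t_j)$ have poles of order $\leq(m_0,m_0)$. We set
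\begin{align}
b=(m_0+1)(1+\deg h),\qquad c_1=\max\nolimits_j\|\partial_j\|_{X,\gamma}\geq1.
\end{align}
We need a sharp form of \ref{prop:harnack} for small polydiscs. It is crucial that $a$ has coefficient $1$ in the exponent below, and that the constants depend neither on $Y$ nor on $z$.

\begin{mylem}\label{lem:small}
Let $Y$ be a cover, and assume $|h(z)|=1$.
\begin{enumerate}[\rm (i)]
\item For $v\in P_a$, we have $\|v\|_{Y,\gamma}\leq\theta^{-1}c_1r^{-a-b}\|v\|_{Y,\gamma(z,r)}$.
\item Let $g\in\cO_C[t]$ with $|g(z)|=1$. For any derivation $w$ of $A[1/g]$, we have $\|w\|_{Y,\gamma(z,r)}\leq\theta^{-2}c_1r^{-1}\|w\|_{Y,\gamma}$.
\end{enumerate}
\end{mylem}
\begin{proof}
(i) The $v(t_j)$ have poles of order $\leq(m_0,a+m_0)$. By \ref{lem:poles}, for $f\in B$ we get $\limsup_n|v^nf|_\gamma^{1/n}\leq r^{-a-b}\|v\|_{Y,\gamma(z,r)}$. The same lemma gives
\begin{align}
\|v\|_{X,\gamma}\leq c_1\max_j|v(t_j)|_\gamma\leq c_1r^{-a-b}\max_j|v(t_j)|_{\gamma(z,r)}\leq c_1r^{-a-b}\|v\|_{Y,\gamma(z,r)}.
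\end{align}
We conclude by \ref{lem:taylor}.

(ii) By \ref{lem:poles} (ii), with $gh$ in place of $h$, we have $|f|_{\gamma(z,r)}\leq|f|_\gamma$ for $f\in B[1/g]$. Applying \ref{lem:taylor} to $M/M_0$, we get $\theta\|\partial_j\|_{X,\gamma(z,r)}\leq\max(r^{-1},c_1)\leq c_1r^{-1}$. Hence
\begin{align}
\|w\|_{X,\gamma(z,r)}\leq\theta^{-1}c_1r^{-1}\max_j|w(t_j)|_\gamma\leq\theta^{-1}c_1r^{-1}\|w\|_{Y,\gamma}.
\end{align}
Moreover, $\limsup_n|w^nf|_{\gamma(z,r)}^{1/n}\leq\|w\|_{Y,\gamma}$ for $f\in B$. We conclude by \ref{lem:taylor} for $C(Y)/M$.
\end{proof}

\begin{myprop}\label{prop:pade}
There are an integer $a$ and a constant $c$ with the following property. For every cover $Y$, there is an $M_0$-basis $s_1,\dots,s_e\in P_a$ of $T$ such that $\|s_i\|_{Y,\gamma}\leq1$ and
\begin{align}
\max_i|f_i|_\gamma\leq c\,\|f_1s_1+\dots+f_es_e\|_{Y,\gamma}\quad\text{for all }f_i\in M_0.
\end{align}
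\end{myprop}
\begin{proof}
(1) We first fix the constants, independently of $Y$. Choose $a$ so large that
\begin{align}\label{eq:count}
e\binom{a+d}{d}>(e-1)\binom{a+b+1+d}{d}.
\end{align}
Put $c_2=\theta^{-3}c_1^2$, choose $r\in|C^\times|$ with $2c_2r<1$, and put $c=4c_2r^{-a-b-1}$.

(2) Let $Y$ be a cover and write $\|\ \|=\|\ \|_{Y,\gamma}$. This norm takes its values in $|C|$, and extends to a norm on the finite-dimensional $\cH(\gamma)$-space
\begin{align}\label{eq:prod}
\cH(\gamma)\otimes_{M_0}T=\prod\nolimits_{x|\gamma}\cH(x)\otimes_MT.
\end{align}
The unit ball $S$ of $(P_a,\|\ \|)$ is bounded and spans $T$ over $M_0$. Choose $s_1,\dots,s_e\in S$ whose determinant with respect to $(\varepsilon_i)$ has $\gamma$-norm at least half of the supremum over all such choices. Let $\ell:T\to M_0$ be one of the coordinate forms of this basis. By Cramer's rule, $|\ell(s)|_\gamma\leq2$ for all $s\in S$. We must show that the operator norm $\Lambda$ of $\ell$ is at most $c$, and we may assume $\Lambda\geq4$.

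(3) Choose a basis $w_1,\dots,w_{e-1}$ of $\operatorname{Ker}\ell$ with $\|w_j\|=1$ and $\max_j|f_j|_\gamma\leq2\|\sum_{j<e}f_jw_j\|$ for all $f_j\in M_0$. Such a basis is obtained by approximating an almost orthogonal basis of the completion. Choose also $w_e\in T$ with $\|w_e\|=1$ and $|\ell(w_e)|_\gamma\geq\Lambda/2$.

We have no control on the poles of the $w_j$, but we can avoid them. Take $g\in\cO_C[t]$ with $|g|_\gamma=1$ such that the $w_j$ are derivations of $A[1/g]$ and the coordinates of the $\varepsilon_i$ in the basis $(w_j)$ lie in $C[t,1/g]$. As $k$ is infinite, there is $z\in\cO_C^d$ with $|g(z)|=|h(z)|=1$.

(4) Each $s\in P_a$ can be written as $\sum_jf_jw_j$ with $f_j\in C[t,1/g]$. We require that $f_1,\dots,f_{e-1}$ vanish to order at least $a+b+2$ at $z$. By \eqref{eq:count}, these $C$-linear conditions have a nonzero solution $s$, which we scale so that $\|s\|=1$. Then
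\[
|f_e|_\gamma=|\ell(s)|_\gamma/|\ell(w_e)|_\gamma\leq4/\Lambda\leq1,
\]
and hence $|f_j|_\gamma\leq2$ for $j<e$. The Taylor coefficients of $f_j$ at $z$ are bounded by $|f_j|_\gamma$, because $|g(z)|=|g|_\gamma=1$. Therefore
\begin{align}
|f_j|_{\gamma(z,r)}\leq2r^{a+b+2}\quad(j<e),\qquad|f_e|_{\gamma(z,r)}\leq4/\Lambda.
\end{align}
Applying \ref{lem:small} (i) to $s$ and \ref{lem:small} (ii) to the $w_j$, we get
\begin{align}
1=\|s\|\leq c_2r^{-a-b-1}\max\big(2r^{a+b+2},\,4/\Lambda\big)=\max(2c_2r,\,c/\Lambda).
\end{align}
Since $2c_2r<1$, it follows that $\Lambda\leq c$.
\end{proof}

\begin{mylem}\label{lem:ax}
Let $y$ be a divisorial point of a cover, above $x$. If a basis $v_1,\dots,v_d$ of $T$ satisfies \eqref{eq:frame} with a constant $c\geq1$ for coefficients in $\cH(x)$, then it satisfies \eqref{eq:frame} for coefficients in $\cH(y)$, with a constant depending only on $c$, $d$ and $p$.
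\end{mylem}
\begin{proof}
The upper bound is clear. By induction on $n$, we find $\kappa_n\geq1$ such that $\max_j|f_j|\leq\kappa_n\|u\|_y$ whenever $u=\sum f_jv_j$ has at most $n$ nonzero coefficients. We can take $\kappa_1=c$.

For $n>1$, we may assume that $f_1=1$ and $\max_j|f_j|=1$. Any $\sigma\in\operatorname{Gal}(\cH(y)/\cH(x))$ preserves $\|\ \|_y$, and $\sigma u-u$ has at most $n-1$ nonzero coefficients. So $|\sigma f_j-f_j|\leq\kappa_{n-1}\|u\|_y$. By Ax's lemma \cite{ax}, an element whose conjugates are within $\epsilon$ of it is within $|p|^{-2}\epsilon$ of the ground field. Thus there are $g_j\in\cH(x)$, with $g_1=1$, such that $|f_j-g_j|\leq|p|^{-2}\kappa_{n-1}\|u\|_y$. Then
\[
c^{-1}\leq\Big\|\sum g_jv_j\Big\|_y\leq c|p|^{-2}\kappa_{n-1}\|u\|_y,
\]
and we take $\kappa_n=c^2|p|^{-2}\kappa_{n-1}$.
\end{proof}

\subsection{}\label{ssec:frames}
We prove theorem \ref{thm:frame}, with $P=P_a$. Here ``bounded'' means bounded independently of $Y$.

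Given $Y$, take $s_1,\dots,s_e$ as in \ref{prop:pade}. By continuity and \eqref{eq:prod}, every element of $\cH(x_0)\otimes_MT$ of norm at most $1$ at the points of $Y$ above $x_0$ is a combination of the $s_i$ with coefficients of norm at most $c$. Choose $v_1,\dots,v_d$ among the $s_i$ so that $|\det(v_i(t_j))|_{x_0}$ is maximal. Each $s_i$ is then an $\cO_{x_0}$-combination of the $v_j$. So \eqref{eq:frame} holds at $x_0$ for coefficients in $\cH(x_0)$.

We claim that the same basis works at any other divisorial point $x$. The above construction, performed at $x$, gives a finite-dimensional space $P'$ independent of $Y$, and a basis $v'_1,\dots,v'_d\in P'$ satisfying \eqref{eq:frame} at $x$ for coefficients in $\cH(x)$. Let $Q\in\mathrm{GL}_d(M)$ express the $v_j$ in terms of the $v_j'$. By \ref{prop:harnack}, the numbers $\|v_j\|_{Y,x}$ and $\|v'_j\|_{Y,x_0}$ are bounded. Hence $Q$ is bounded at $x$, and $Q^{-1}$ is bounded at $x_0$.

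Now $\det Q=\det(v_i(t_j))/\det(v'_i(t_j))$. The numerator and denominator lie in a fixed finite-dimensional $C$-subspace of $M$, on which $|\ |_x$ and $|\ |_{x_0}$ are equivalent. As $|\det Q|_{x_0}^{-1}$ is bounded, so is $|\det Q|_x^{-1}$. Thus $Q^{-1}$ is bounded at $x$, which proves the claim. The theorem follows by \ref{lem:ax}.

\subsection{}
We deduce corollary \ref{cor:diff}. By \ref{ssec:coord}, $\cO_y$ is finite free over $\cO_x$. So $\Omega^1_{\cO_y/\cO_x}$ is killed by a power of $p$, and equals $\Omega_y/\cO_y\Omega_x$. Hence $|a_1(Y,x)\cdots a_q(Y,x)|$ is the maximum of $|\ |_y$ on $\wedge^q\Omega_x$. By \ref{thm:frame}, it agrees up to bounded factors with
\[
\max_{j_1<\dots<j_q}\|v_{j_1}\wedge\dots\wedge v_{j_q}\|_x,
\]
where the norm is dual to $|\ |_x$. These polyvectors lie in a fixed finite-dimensional $C$-subspace of $\wedge^q_MT$, on which the norms at $x$ and $x'$ are equivalent. Taking quotients for successive values of $q$ gives the corollary.

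\section{Sen Foliation}\label{sec:fol}

\begin{mydefn}\label{defn:fol}
Let $\wt X=(Y_n)_n$ be a tower and $x$ a divisorial point of $X$. The \emph{Sen foliation} of $\wt X$ is
\begin{align}
\cF=\{v\in T\ |\ \sup\nolimits_n\|v\|_{Y_n,x}<\infty\}.
\end{align}
\end{mydefn}

It is an $M$-subspace of $T$, and it is independent of $x$ by \ref{prop:harnack}. It is stable under the bracket, since $\|[v,w]\|_y\leq\|v\|_y\|w\|_y$. This gives \ref{thm:main} (i) and uniqueness. A priori there could be further bounded directions, with coefficients transcendental over $M$. The next proposition excludes them.

We fix a divisorial point $\wt x=(y_n)_n$ above $x$, and put $L=\bigcup_n\cH(y_n)$.

\begin{myprop}\label{prop:limit}
The space $\cF$ is spanned by $P\cap\cF$. The seminorm $|\alpha|_\infty=\lim_n|\alpha|_{y_n}$ on $L\otimes_M\wedge^q\Omega$ factors through a norm on $L\otimes_M\wedge^q\cF^\vee$, equivalent to the maximum norm in any basis.
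\end{myprop}
\begin{proof}
The norms $\|\ \|_{y_n}$ on $P$ increase. So the dual norms $|\ |_n$ on the $C$-dual $P^\vee$ decrease to a seminorm; let $V$ be its kernel. The seminorm is a norm on the finite-dimensional space $P^\vee/V$. Hence, for $s\in P$ annihilated by $V$, there is $c_s$ such that $|\lambda(s)|\leq c_s|\lambda|_n$ for all $\lambda\in P^\vee$ and all $n$. This means $\|s\|_{y_n}\leq c_s$, so $s\in\cF$. Consequently, every $\lambda\in P^\vee$ vanishing on $P\cap\cF$ lies in $V$.

Let $\alpha\in\Omega$ vanish on $P\cap\cF$. For $s\in P$, write $\alpha(s)=\sum_i\lambda_i(s)g_i$, where the $g_i\in M$ are linearly independent over $C$. Then all the $\lambda_i$ lie in $V$. If $v_1^{(n)},\dots,v_d^{(n)}\in P$ is the basis attached to $Y_n$ by \ref{thm:frame}, it follows that $|\alpha(v_j^{(n)})|_x\to0$. By \eqref{eq:frame}, $|\alpha|_{y_n}\to0$. In particular, $|\alpha(v)|_x\leq|\alpha|_{y_n}\|v\|_{y_n}\to0$ for $v\in\cF$. This proves the first assertion, and shows that $|\alpha|_\infty=0$ for all $\alpha\in\Omega$ vanishing on $\cF$.

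Finally, extend a basis $w_1,\dots,w_m$ of $\cF$ to a basis of $T$, with dual basis $\alpha_1,\dots,\alpha_d$. Let $\alpha=\sum_If_I\alpha_I$ be a $q$-form with coefficients in $L$. The terms with $I\not\subseteq\{1,\dots,m\}$ have seminorm zero. For the others, $|f_I|\leq|\alpha|_\infty\prod_{i\in I}\sup_n\|w_i\|_{y_n}$. The second assertion follows.
\end{proof}

\subsection{}
We prove \ref{thm:main} (ii). Let $K_n$ be the complex of continuous cochains of $G_{y_n}$ with values in $\cO_{C_x}(q)$, and $K=\varinjlim_nK_n$. Its terms are $p$-torsion free, and $K/p^m$ is the cochain complex of $G_{\wt x}$ with values in $\cO_{C_x}(q)/p^m$. So the $p$-adic completion $\widehat K$ computes $H^*(G_{\wt x},\cO_{C_x}(q))$.

By \ref{thm:hyodo}, the torsion of every $H^i(K)$ is killed by $p^2$; the twist is irrelevant here, as $C$ contains all roots of unity. In the exact sequences
\begin{align}
0\longrightarrow H^i(K)/p^m\longrightarrow H^i(K/p^m)\longrightarrow H^{i+1}(K)[p^m]\longrightarrow0,
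\end{align}
the right terms therefore form a pro-zero system. Hence $H^q(\widehat K)$ is the $p$-adic completion of $H^q(K)$.

Again by \ref{thm:hyodo}, $\delta$ identifies the torsion-free quotient of $H^q(K)$, up to $p^2$, with $\bigcup_n\wedge^q\Omega_{y_n}$. This union lies between the open and the closed unit ball of $|\ |_\infty$. Thus $H^q(G_{\wt x},C_x(q))$ is the separated completion of $L\otimes_M\wedge^q\Omega$ for $|\ |_\infty$. By \ref{prop:limit}, this is $\cH(\wt x)\otimes_M\wedge^q\cF^\vee$.

\subsection{}
We prove \ref{thm:main} (iii). If $\cH(\wt x)$ is perfectoid, then $H^1(G_{\wt x},C_x(1))=0$ by almost purity, so $\cF=0$.

Conversely, assume $\cF=0$ and let $f\in\cO_L$. By \ref{prop:limit}, $\df f\in p\Omega_{y_n}$ for large $n$. Take coordinates $t$ at $y_n$. The ring $\cO_{y_n}/p$ is \'etale over a localization of $(\cO_C/p)[t]$, and Frobenius is surjective on $\cO_C/p$. So $\cO_{y_n}/p$ is free over its subring of $p$-th powers, with basis $t^\alpha$, $0\leq\alpha_j<p$. Write $f\equiv\sum_\alpha f_\alpha^pt^\alpha$. The congruences $t_j\partial_jf\equiv0$ give $f_\alpha^p\equiv0$ for $\alpha\neq0$. Hence $f\equiv f_0^p \bmod p$, and $\cH(\wt x)$ is perfectoid.

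\subsection{}
We prove \ref{thm:main} (iv). On an affine neighborhood of $z$, there are \'etale coordinates $u_1,\dots,u_d$ and a basis $w_1,\dots,w_m$ of the subbundle $\cF$ with $w_i(u_j)=\delta_{ij}$ for $i,j\leq m$. The $w_i$ commute, because their brackets lie in $\cF$ and kill $u_1,\dots,u_m$.

Let $U$ be a small closed polydisc around $z$, $x$ its Shilov point, and $U_n$ its inverse image in $Y_n^{\an}$. The point $x$ is divisorial, and the Shilov boundary of $U_n$ is the fiber above $x$. So the $w_i$ act on $\cO(U_n)$ with norm at most $c$ for the supremum norm, where $c$ is independent of $n$. For $z_n\in Y_n(C)$ above $z$, the homomorphism
\begin{align}
f\longmapsto\sum\nolimits_{\alpha\in\bb{N}^m}(w^\alpha f)(z_n)\,s^\alpha/\alpha!
\end{align}
defines a map to $U_n$ from the $m$-dimensional polydisc of any fixed radius less than $\theta/c$. All these maps lift the same parametrization of the leaf through $z$. A Galois cover with a section is split. This completes the proof of \ref{thm:main}.

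\begin{myrem}\label{rem:ex}
(1) The leaves of $\cF$ need not be algebraic. Let $X=\bb{G}_m^d$ and $a_2,\dots,a_d\in\bb{Z}_p$. Let $Y_n$ be obtained by adjoining a $p^n$-th root of $t_1t_2^{a_2}\cdots t_d^{a_d}$, with exponents taken modulo $p^n$. A basis as in \ref{thm:frame} consists of $p^nt_1\partial_1$ and the $t_j\partial_j-a_jt_1\partial_1$. The foliation is the kernel of $\df\log t_1+\sum_{j\geq2}a_j\,\df\log t_j$.

(2) The results fail for affinoids. Over the closed unit disc, adjoin a $p^n$-th root of $1+p^2t^n$, for $n$ prime to $p$. The norm of $\partial/\partial t$ above the Gauss point is at least $|p|^{2-n}$, but all these covers split over $|t|\leq|p|$.
\end{myrem}

\section{Vanishing of Completed Cohomology}\label{sec:van}

\subsection{}\label{ssec:setup}
We keep the assumptions of \ref{cor:van}. By \ref{prop:limit}, the condition on $\cF$ means that $|\beta|_{y_n}\to0$ for all $(d-1)$-forms $\beta$.

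Under an algebraically closed complete extension of $C$, the points $y_n$ extend compatibly, by the tensor product norm, to divisorial points with the same coordinates. So this condition is preserved, and so is the cohomology. We may therefore assume $|C^\times|=\bb{R}_{>0}$.

At every divisorial point of the tower, the inseparable degree of $k(y_n)/k(x)$ tends to infinity. Otherwise the norms $\|\ \|_{y_n}$ would be eventually constant by \ref{ssec:coord}, and $\cF=T$. In particular, the degrees of the $Y_n$ are divisible by arbitrarily high powers of $p$, which proves \ref{cor:van} for $i=2d$.

For $i=2d-1$, by Poincar\'e duality we must show that any system $\xi_n\in H^1_{\textrm{\'et}}(Y_n,\bb{F}_p)$ compatible with the trace maps is zero. We fix such a system and identify $\bb{F}_p$ with $\mu_p$.

\begin{mylem}\label{lem:split}
The class $\xi_n$ is trivial over $\cH(y)$ for every divisorial point $y$ of $Y_n$.
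\end{mylem}
\begin{proof}
For $m\geq n$, let $u_m\in C(Y_m)^\times$ represent $\xi_m$ at the generic point. Its norm $f_m\in C(Y_n)^\times$ represents $\xi_n$. For $\beta\in\wedge^{d-1}\Omega_y$, the projection formula gives
\begin{align}
\delta(\df\log f_m\wedge\beta)=\sum\nolimits_{y'|y}\operatorname{cores}_{y'/y}\delta(\df\log u_m\wedge\beta),
\end{align}
where $y'$ runs through the points of $Y_m$ above $y$. We have $|\df\log u_m|_{y'}\leq1$, while $|\beta|_{y'}$ is independent of $y'$ and tends to $0$. Corestriction preserves integral classes. So \ref{thm:hyodo} (ii) shows that $|\df\log f_m|_y\to0$.

Let $y^*$ be a point above $y$ of the field $C(Y_n)(f_m^{1/p})$, which does not depend on $m$. Take coordinates $t$ at $y$, fix $j$, and put $\tau(g)=\sum_i\partial_j^i(g)s^i/i!$. For $g\in\cH(y)$, the coefficients of $\tau(g)$ are bounded by $|g|_y$. Moreover,
\begin{align}
\tau(f_m^{1/p})=f_m^{1/p}\exp\Big(p^{-1}\int_0^s\tau(\partial_jf_m/f_m)\,\df s\Big).
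\end{align}
Given $r<1$, this series converges on the closed disc of radius $r$ for large $m$. So $\tau$ is bounded on $\cH(y^*)$ for that radius. As in \ref{lem:taylor}, we get $\|\partial_j\|_{y^*}\leq1/r$. Letting $r\to1$, we find that the $\df t_j$ form a basis of $\Omega_{y^*}$. Thus $\xi_n$ is unramified at $y$.

The same holds for $\xi_m$ at each $y'$. So its restriction to $\cH(y')$ comes from the maximal unramified subextension of $\cH(y')/\cH(y)$. For large $m$, the degree of $\cH(y')$ over this subextension is divisible by $p$, so corestriction kills this class. Summing over $y'$ gives the lemma.
\end{proof}

\subsection{}
We now restrict to a curve. Embed $X$ in a projective space, and take a general linear projection $X\dashrightarrow\bb{P}^{d-1}$. As $\cF\neq T$, its fibers are tangent to a vector field $v\in T\setminus\cF$. Let $C'$ be a completed algebraic closure of $C(\bb{P}^{d-1})$ for the Gauss norm. The closure of the geometric generic fiber is a smooth linear curve section $Z\subseteq X_{C'}$. By the Lefschetz theorem, its inverse image in any connected finite \'etale cover of $X_{C'}$ is connected. Let $Z_n$ be its inverse image in $(Y_n)_{C'}$, and $W_n\to Z_n$ the $\bb{F}_p$-torsor defined by $\xi_n$. It suffices to show that each $W_n$ is trivial, and after renumbering we only treat $W_0$.

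A type $2$ point of $Z_n^{\an}$ restricts to a divisorial point of $C(Y_n)$. This has two consequences. First, $W_n$ splits at every type $2$ point, by \ref{lem:split}. Second, the operator norm of $v$ is unbounded along the tower above any type $2$ point $z$ of $Z_0^{\an}$. As in \ref{ssec:setup}, the residual inseparable degrees above $z$ therefore tend to infinity.

\subsection{}
We finish the proof of corollary \ref{cor:van}. Fix isomorphisms between $W_n$ and the norm of the torsor $W_{n+1}$.

For a type $2$ point $z\in Z_0^{\an}$, take $n$ such that $p$ divides $[\cH(z'):\cH(z)]$ for all $z'\in Z_n^{\an}$ above $z$. Trivializations of $W_n$ at these points induce, by the norm, a point $s(z)$ of $W_0^{\an}$ above $z$. Changing them by constants $a_{z'}\in\bb{F}_p$ translates $s(z)$ by
\[
\sum\nolimits_{z'}[\cH(z'):\cH(z)]\,a_{z'}=0.
\]
So $s(z)$ does not depend on the trivializations. By transitivity of the norm, it does not depend on $n$.

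We use two facts on finite morphisms of curves (\cite{abbr} \S4 and \S5). There is a skeleton $\Gamma$ of $Z_0^{\an}$ whose inverse image $\Gamma'$ is a skeleton of $W_0^{\an}$. Also, the local degree along a branch issuing from a type $2$ point is the ramification index of the map of residue curves at the corresponding closed point.

Every point $z\in\Gamma$ is of type $2$, since $|C'^\times|=\bb{R}_{>0}$. Choose $n$ such that the maps of residue curves above $z$ are inseparable. All their ramification indices are then divisible by $p$, so the same $n$ computes $s$ on a neighborhood of $z$ in $\Gamma$. Trivializations at the points $z'$ extend to neighborhoods of these points. Hence $s:\Gamma\to\Gamma'$ is a continuous section. The $p$ translates of $s(\Gamma)$ disconnect $\Gamma'$. Thus $W_0$ is disconnected, and so it is trivial.

\end{document}
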